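\documentclass[a4paper,10pt]{amsart}

\usepackage{amssymb, amsthm, amsmath}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mO}{\mathcal{O}}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Tschirnhaus-Weierstrass coordinates]{Tschirnhaus-Weierstrass coordinates and birational equivalence in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that in characteristic zero and in every fixed dimension, birational equivalence of varieties of general type is decidable in deterministic polynomial time. The input may be arbitrarily singular. Within the same time bound one can compute all birational maps between two such varieties, and a complete birational invariant. The proof equips every variety of general type with a transcendence basis that all birational maps preserve.
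\end{abstract}

\maketitle

\section{Introduction}

Two elliptic curves $y^2=x^3+ax+b$ over an algebraically closed field of characteristic zero are isomorphic exactly when they have the same invariant
\[j=1728\,\frac{4a^3}{4a^3+27b^2},\]
and the isomorphisms that respect the points at infinity can be read off from the equations. For curves of higher genus, the algorithm of Hess \cite{hess} computes all birational isomorphisms by matching Weierstrass places. Schicho and Sevilla \cite{ss} gave a normal form for pointed curves in which the isomorphisms become scalings.

Our goal is to solve the same problem efficiently in every dimension. The counterparts of curves of genus at least two are the varieties of general type. Every variety is birational to a hypersurface, so we take a single polynomial as the description of a variety. The main result, stated in full as Theorem \ref{TH: main}, is the following.

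\begin{quote}\itshape
Fix $n$. There is a deterministic polynomial time algorithm which, given two $n$-dimensional hypersurfaces of general type over a number field, decides whether they are birational and finds all birational maps between them, over the ground field and over its algebraic closure.
\end{quote}

No assumption is made on the singularities, and ``general type'' refers to a smooth model. We also obtain a substitute for $j$: a polynomial, computable in polynomial time, which is the same for two varieties of general type if and only if they are geometrically birational.

The problem was known to be decidable, by an argument of Totaro \cite[Remark 12.3]{poonen}. Yasuda \cite{yasuda} decides isomorphism of smooth varieties with big canonical sheaf by computing Hilbert schemes, and Truong \cite{truong} decides the existence of birational maps of bounded degree. These methods solve polynomial systems in a number of unknowns that grows with the input. To our knowledge no polynomial bound was available even for surfaces. Algorithms for the related problem of projective equivalence exist for special classes, such as rational surfaces \cite{jls}.

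The proof has two parts. The first computes pluricanonical forms. Beck and Schicho \cite{bs} showed how to do this from a formal desingularization, which Beck \cite{beck} constructs for surfaces. In general their method calls a resolution algorithm, for which the bounds of \cite{bgmw} are not elementary. We show that polynomially many explicit arcs are enough. Here we borrow Jung's method of projections, the induction by fibrations in lines of Bogomolov and Pantev \cite{bp}, and the idea of centering at truncated roots from cell decomposition in valued fields \cite{pas}. The second part constructs canonical coordinates. We attach auxiliary points to the variety, normalise a basis of sections by cancelling coefficients in the spirit of \cite{ss}, and then eliminate the points. Using the coefficients of a normal form as invariants is the principle of moving frames; see \cite{krv} for algebraic curves.

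There are two side results, again in fixed dimension and polynomial time. One can compute the plurigenera of any variety, and one can decide projective equivalence of non-uniruled varieties in projective spaces of unbounded dimension. The latter covers polarised K3 surfaces, abelian varieties and Calabi-Yau varieties. The exponents in our bounds grow quickly with $n$, and we do not claim that the algorithm is practical.

Section \ref{SECTION: motivation} explains the strategy with two examples. Pluricanonical forms are treated in Section \ref{SECTION: forms} and canonical coordinates in Section \ref{SECTION: coordinates}. Section \ref{SECTION: computational} contains the complexity analysis and the main theorem.

\section{Motivation and example}\label{SECTION: motivation}

All fields have characteristic zero and all varieties are geometrically integral. We write $\bar k$ for an algebraic closure of $k$.

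\begin{example}
Consider two elliptic curves $y^2=x^3+ax+b$ and $y'^2=x'^3+a'x'+b'$ with $aba'b'\neq0$. An isomorphism that respects the points at infinity satisfies
\[x'=u^2x,\qquad y'=u^3y,\qquad a'=u^4a,\qquad b'=u^6b\]
for some constant $u$. Whatever $u$ is, the function $f=ax/b$ corresponds to $f'=a'x'/b'$. So both function fields are finite extensions of one rational function field, and the isomorphisms are isomorphisms of extensions. They can be found by factoring the minimal polynomial of $y$ over the second field.
\end{example}

In dimension $n$ we will construct $n$ algebraically independent functions with the same property, and without a marked point. The search for birational maps then becomes a factorisation problem in a fixed number of variables.

The construction starts from a birationally invariant linear system, so we must recognise regular pluricanonical forms on a singular model.

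\begin{example}\label{EX: cone}
Let $F=y^3-x_1^3-x_2^3$. Blowing up the origin resolves the surface $F=0$, and $dx_1\wedge dx_2/F_y$ acquires a simple pole along the exceptional curve. Thus $G\cdot(dx_1\wedge dx_2/F_y)^{\otimes m}$ is regular on the resolution exactly when the polynomial $G$ vanishes to order at least $m$ on the arc
\[x_1=s_1t,\qquad x_2=s_2t,\qquad y=(s_1^3+s_2^3)^{1/3}\,t,\]
where $s_1,s_2$ are indeterminates. This is a linear condition on $G$.
\end{example}

In general we will write down such arcs one coordinate at a time. Resolutions will occur in the proofs, but the algorithm never computes one.

\section{Pluricanonical forms}\label{SECTION: forms}

In this section $k\subset\C$. Let $F\in k[x_1,\ldots,x_n,y]$ be absolutely irreducible of total degree $d\geq2$, and monic of degree $d$ in $y$. Let $U$ be the affine hypersurface $F=0$, and let $\tilde U\to U$ be a projective resolution which is an isomorphism over the smooth locus. For $m\geq1$ and $G\in k[x_1,\ldots,x_n,y]$ put
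\[dx=dx_1\wedge\cdots\wedge dx_n,\qquad \omega_G=G\cdot(dx/F_y)^{\otimes m}.\]
We want to know when $\omega_G$ is regular on $\tilde U$. This can be checked over $\C$.

\begin{definition}
Put $x_{n+1}=y$ and $P_{n+1}=F$. For $i=n,\ldots,0$, let $D_i\in k[x_1,\ldots,x_i]$ be the discriminant of $P_{i+1}$ with respect to $x_{i+1}$, and let $P_i$ be the squarefree part of $D_i$. At each step we change $x_1,\ldots,x_i$ linearly and rescale $P_i$, so that it is monic in $x_i$ of degree equal to its total degree. A constant $P_i$ is taken to be $1$, with discriminant $1$.
\end{definition}

With $\delta=d^{2^n}$, all these polynomials have degree at most $\delta$, so $D_i$ divides $P_i^\delta$. In the coordinate ring of $U$, the function $F_y$ divides $D_n$ and hence $P_n^\delta$.

Braces denote convergent power series. We will use the Abhyankar-Jung theorem (see \cite{pr}): if a monic polynomial over $\C\{w_1,\ldots,w_\nu,z_1,\ldots,z_s\}$ has as discriminant a unit times a monomial in $z$, then its roots lie in $\C\{w,z_1^{1/e},\ldots,z_s^{1/e}\}$ for some $e$. This ring is factorial, so the difference of two distinct roots is also a unit times a monomial.

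\begin{definition}
Let $A=\C\{w_1,\ldots,w_\nu,t\}$. A tuple $\gamma\in A^{n+1}$ is a \emph{monomial germ} when $F(\gamma)=0$ and each of $P_1(\gamma),\ldots,P_n(\gamma)$ is a unit times a power of $t$.
\end{definition}

For instance, take local coordinates at a general point of a prime divisor of $\tilde U$, with the divisor given by $t=0$. Then the functions $x_1,\ldots,x_n,y$ form a monomial germ. The powers of $t$ can be arbitrarily large. The next lemma trades them for small powers of several variables.

\begin{lemma}\label{LEMMA: small exponents}
There is an explicit number $B=B(n,d)$, polynomial in $d$ for fixed $n$, with the following property. For every monomial germ $\gamma$ there are positive integers $c_1,\ldots,c_s$ and $\varphi\in A\{z_1,\ldots,z_s\}^{n+1}$ such that
\begin{enumerate}
\item $F(\varphi)=0$, and the substitution $z_l=t^{c_l}$ turns $\varphi$ into $\gamma$;
\item $P_n(\varphi)$ is a unit times a monomial in $z$ of total degree at most $B$.
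\end{enumerate}
\end{lemma}

\begin{proof}
Define
\[B_0=1,\qquad C_i=(2n+1)\,\delta\,(2n\delta^5B_i)^{2n},\qquad B_{i+1}=(2n+2)\,\delta^2B_iC_i,\]
and put $B=B_{n+1}$. By induction on $i\leq n$ we construct $\varphi_1,\ldots,\varphi_i$ in $s\leq2i$ variables $z$ which specialise to $\gamma_1,\ldots,\gamma_i$, and for which $P_i(\varphi)$ is a unit times a monomial in $z$ of degree at most $B_i$. For $i=0$ there is nothing to do. Assume the claim for some $i<n$. If $P_{i+1}=1$, take $\varphi_{i+1}=\gamma_{i+1}$. Otherwise we proceed as follows.

\emph{The roots.} The roots $\xi_j$ of $P_{i+1}(\varphi_1,\ldots,\varphi_i,T)$ lie in $A\{z^{1/e}\}$. For $j\neq l$, the difference $\xi_j-\xi_l$ is a unit times a monomial $z^{\lambda_{jl}}$ of degree at most $\delta B_i$. Let $v\in\Z^s$ act on $A\{z^{1/e}\}$ by multiplying $z^\lambda$ by $\exp(2\pi\sqrt{-1}\,\langle\lambda,v\rangle)$. This permutes the roots. The stabiliser of $(\xi_j,\xi_l)$ has index at most $\delta^2$ and pairs integrally with $\lambda_{jl}$. Hence the entries of $\lambda_{jl}$ have a common denominator at most $\delta^2$.

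Write $*$ for the substitution $z_l^{1/e}\mapsto t^{c_l/e}$. It turns the action of $c=(c_1,\ldots,c_s)$ into the generator $t^{1/e}\mapsto\exp(2\pi\sqrt{-1}/e)\,t^{1/e}$ of the Galois group of $\C\{w,t^{1/e}\}$ over $A$. The product of the $\gamma_{i+1}-\xi_j^*$ is $P_{i+1}(\gamma)$, so each of them is a unit times some $t^{\rho_j}$. Put
\[\rho=\max_j\rho_j,\qquad r=\lceil\rho\rceil,\qquad S=\{j:\rho_j=\rho\}.\]

\emph{The center.} The set $S$ is a class of the equivalence relation ``$j=l$ or $\langle\lambda_{jl},c\rangle\geq\rho$'', which is invariant under $\Z^s$. So its stabiliser $N\subset\Z^s$ has index at most $\delta$. Moreover $c\in N$, because $\gamma_{i+1}\in A$. Let $\eta$ be the average of the $\xi_l$ with $l\in S$. It is fixed by $N$, so all its exponents pair integrally with $N$. In particular $\gamma_{i+1}-\eta^*$ lies in $A$. Being divisible by $t^\rho$, it equals $t^rg$ with $g\in A$.

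Take a new variable $u$, set $u^*=t^r$, and let $\psi=\eta+ug$. Then $\psi^*=\gamma_{i+1}$, and
\begin{equation}\label{EQ: ideal}
\psi-\xi_j\in\bigl(u,\ z^{\lambda_{lj}}:l\in S\setminus\{j\}\bigr).
\end{equation}
Under $*$, every generator of this ideal becomes a power of $t$ with exponent at least $\rho_j$.

\emph{The substitution.} Consider the following linear forms on $\R^{s+1}$: the last coordinate, and the $\lambda_{jl}$ applied to the first $s$ coordinates. Let $\sigma\subset\R_{\geq0}^{s+1}$ be the cone cut out by all weak inequalities between two of these forms that hold at the point $p=(c,r)$. After clearing denominators, the inequalities have integer coefficients of absolute value at most $\delta^5B_i$. By Cramer's rule, the edges of $\sigma$ are spanned by vectors of $N\times\Z$ with entries at most $\delta(2n\delta^5B_i)^{2n}$.

By Carath\'eodory's theorem, $p$ is a nonnegative real combination of at most $s+1$ of these vectors. Round the coefficients down and treat the remainder as one more vector. This gives
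\[p=\sum_l c'_la_l,\qquad a_l\in\sigma\cap(N\times\Z),\]
with at most $s+2$ terms, positive integers $c'_l$, and all entries of the $a_l$ at most $C_i$. Now substitute
\[z^\lambda u^j\ \longmapsto\ \prod_l (z'_l)^{\langle(\lambda,j),a_l\rangle}.\]
Every old variable $z_l$ goes to a nonconstant monomial since $c_l>0$, so this is defined on convergent series. It sends $\varphi_1,\ldots,\varphi_i,\psi$ into $A\{z'\}$, because $a_l\in N\times\Z$. We take their images as the new $\varphi_1,\ldots,\varphi_{i+1}$. Following the substitution by $z'_l=t^{c'_l}$ gives $*$.

As the $a_l$ lie in $\sigma$, the generators in \eqref{EQ: ideal} become totally ordered by divisibility. So the image of $\psi-\xi_j$ is $\mu_jh_j$, where $\mu_j$ is the image of one generator and $h_j\in A\{z'^{1/e}\}$. At $z'=t^{c'}$ this product is a unit times $t^{\rho_j}$, while $\mu_j$ has order at least $\rho_j$. Therefore $h_j$ is a unit. It follows that $P_{i+1}(\varphi)$ is a unit times $\prod_j\mu_j$, a monomial of degree at most $B_{i+1}$. This completes the induction.

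\emph{The last coordinate.} Let now $\xi_j$ be the roots of $F(\varphi_1,\ldots,\varphi_n,T)$. The $\xi_j^*$ are distinct, and one of them, say $\xi_1^*$, is $\gamma_{n+1}$. Hence $c$ lies in the stabiliser $N$ of $\xi_1$, which has index at most $d$. Make the same kind of substitution, without $u$ and with $\sigma=\R^s_{\geq0}$. The image of $\xi_1$ has integer exponents and we take it as $\varphi_{n+1}$. The monomial in $P_n(\varphi)$ now has degree at most $B$.
\end{proof}

\begin{lemma}\label{LEMMA: small pole}
If $\omega_G$ is not regular on $\tilde U$, then it has a pole along a prime divisor $E\subset\tilde U_\C$ with $\ord_EP_n\leq B$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the monomial germ at a general point of some polar divisor, and let $\varphi$ be as in Lemma \ref{LEMMA: small exponents}. The pullback $\varphi^*\omega_G$ is a meromorphic section of $(\Omega^n)^{\otimes m}$ on a polydisc with coordinates $w,t,z$. Since $F_y$ divides $P_n^\delta$, it can have poles only along the hyperplanes $z_l=0$. It is not holomorphic, because its pullback to $z=t^c$ is $\omega_G$. So it has a pole along one such hyperplane $Z$.

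Outside these hyperplanes, $\varphi$ maps into the smooth locus of $U$. As $\tilde U\to U$ is projective, $\varphi$ lifts meromorphically to $\tilde U$, and the lift is holomorphic near a general point of $Z$. There it must map $Z$ into a polar divisor $E$ of $\omega_G$. Then $\ord_EP_n\leq\ord_ZP_n(\varphi)\leq B$.
\end{proof}

Next we describe arcs that detect such a pole.

\begin{definition}
Let $\kappa$ be an algebraically closed field and let $Q\in\kappa[t][T]$ be monic and squarefree. For $r\geq1$, an \emph{$r$-jet} of $Q$ is a polynomial $\eta\in\kappa[t]$ of degree less than $r$ with $\ord_t(\xi-\eta)>r-1$ for some Puiseux root $\xi$ of $Q$. By convention every $Q$ has the single $0$-jet $\eta=0$.
\end{definition}

\begin{definition}
Let $s_1,\ldots,s_n$ be indeterminates, and let $\kappa_0\subset\cdots\subset\kappa_n$ be algebraic closures of the fields $k(s_1,\ldots,s_i)$. A \emph{test arc} of \emph{weight} $r=r_1+\cdots+r_n$ is a tuple $\alpha\in\kappa_n[[t]]^{n+1}$ such that
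\begin{enumerate}
\item for $i\leq n$ we have $\alpha_i=\eta_i+s_it^{r_i}$, where $\eta_i\in\kappa_{i-1}[t]$ is an $r_i$-jet of $P_i(\alpha_1,\ldots,\alpha_{i-1},T)$;
\item $F(\alpha)=0$, and $P_n(\alpha)$ vanishes at $t=0$.
\end{enumerate}
\end{definition}

The arc of Example \ref{EX: cone} is a test arc of weight $2$. The matrix $(\partial\alpha_i/\partial s_j)_{i,j\leq n}$ is triangular, with
\begin{equation}\label{EQ: jacobian}
\det(\partial\alpha_i/\partial s_j)=t^r.
\end{equation}
In particular the $\alpha_i$ with $i\leq n$ are algebraically independent over $k$, so the polynomials in (1) are indeed squarefree.

\begin{theorem}\label{TH: test arcs}
The form $\omega_G$ is regular on $\tilde U$ if and only if
\begin{equation}\label{EQ: test}
\ord_tG(\alpha)\ \geq\ m\bigl(\ord_tF_y(\alpha)-r+1\bigr)
\end{equation}
for every test arc $\alpha$ of weight $r\leq\delta B$.
\end{theorem}

\begin{proof}
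Necessity: a test arc embeds $k(U)$ in $\kappa_n((t))$, and it lifts to $\tilde U$ by properness. Its center is not the generic point, since $P_n$ vanishes there. Choose \'etale coordinates $v_1,\ldots,v_n$ near the center and write $\omega_G=h\cdot(dv)^{\otimes m}$ with $h$ regular. By \eqref{EQ: jacobian},
\[G(\alpha)\,t^{mr}/F_y(\alpha)^m=h(\alpha)\det\bigl(\partial v_i(\alpha)/\partial s_j\bigr)^m.\]
The constant terms of the $v_i(\alpha)$ lie in the residue field of the center, so they are algebraically dependent over $k$. Hence the determinant vanishes at $t=0$, and the right side has order at least $m$. This is \eqref{EQ: test}.

Sufficiency: suppose that $\omega_G$ is not regular, and take $E$ as in Lemma \ref{LEMMA: small pole}. With $a=\ord_Edx$ and $b=\ord_EF_y$ we have
\begin{equation}\label{EQ: pole}
\ord_EG<m(b-a),\qquad 0\leq a<b\leq\delta B.
\end{equation}
Choose coordinates $w_1,\ldots,w_{n-1},v$ at a general point of $E$, with $E$ given by $v=0$. Substituting $v=(1+w_n)t$ into $x_1,\ldots,x_n,y$ gives a monomial germ $\gamma$ over $A=\C\{w_1,\ldots,w_n,t\}$. The determinant $\det(\partial\gamma_i/\partial w_j)_{i,j\leq n}$ has order $a+1$ in $t$.

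We build a test arc through which $\gamma$ factors. Suppose that $g_1,\ldots,g_i\in A$ have been chosen. Let $\mO_i$ be the ring of germs of holomorphic functions of $s_1,\ldots,s_i$ at $(g_1(0),\ldots,g_i(0))$, and let $*$ now denote the substitution $s_j=g_j$. Suppose also that $\alpha_1,\ldots,\alpha_i\in\mO_i[t]$ have the form required in (1), that $\alpha_j^*=\gamma_j$, and that $P_i(\alpha)$ is a unit of $\mO_i\{t\}$ times a power of $t$. If $P_{i+1}=1$, take $\alpha_{i+1}=s_{i+1}$ and $g_{i+1}=\gamma_{i+1}$.

Otherwise the roots $\xi_j$ of $P_{i+1}(\alpha_1,\ldots,\alpha_i,T)$ lie in $\mO_i\{t^{1/e}\}$, and their coefficients are algebraic over $k(s_1,\ldots,s_i)$. Their differences are units times powers of $t$, so $*$ preserves the orders of the differences. Each $\gamma_{i+1}-\xi_j^*$ is a unit times some $t^{\rho_j}$. Number the roots so that $\rho=\rho_1$ is maximal. Every conjugate of $\xi_1$ over $\mO_i\{t\}$ also has $\rho_j=\rho$, and so differs from $\xi_1$ by a multiple of $t^\rho$. Consequently the terms of $\xi_1$ of order less than $\rho$ have integer exponents. Their sum $\eta_{i+1}$ is an $r_{i+1}$-jet, where $r_{i+1}=\lceil\rho\rceil$. We can then define $g_{i+1}\in A$ and $\alpha_{i+1}$ by
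\[\gamma_{i+1}=\eta_{i+1}^*+g_{i+1}t^{r_{i+1}},\qquad \alpha_{i+1}=\eta_{i+1}+s_{i+1}t^{r_{i+1}}.\]
Both $\alpha_{i+1}-\xi_1$ and $\xi_1-\xi_j$ are divisible by $t^{\rho_j}$. The quotient $(\alpha_{i+1}-\xi_j)/t^{\rho_j}$ becomes a unit under $*$, so it is a unit. Thus $P_{i+1}(\alpha)$ is a unit times a power of $t$, and we can continue up to $i=n$.

Exactly one root of $F(\alpha_1,\ldots,\alpha_n,T)$ is sent to $\gamma_{n+1}$ by $*$. It equals all its conjugates, so it lies in $\mO_n\{t\}$; call it $\alpha_{n+1}$. Now $F_y(\alpha)$ divides $P_n(\alpha)^\delta$, so it is a unit times a power of $t$, and applying $*$ shows that this power is $t^b$. Since $b>0$, the series $P_n(\alpha)$ vanishes at $t=0$. After embedding the coefficients in $\kappa_n$, we have a test arc $\alpha$.

The chain rule and \eqref{EQ: jacobian} give $r\leq a+1$. By \eqref{EQ: pole} we get $r\leq\delta B$ and
\[\ord_tG(\alpha)\leq\ord_tG(\gamma)=\ord_EG<m(b-a)\leq m(b-r+1).\]
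So $\alpha$ violates \eqref{EQ: test}.
\end{proof}

\begin{remark}\label{REM: projective}
The projective closure of $U$, in coordinates $(x_0:\cdots:x_n:y)$, is covered by the $n+1$ charts $x_j\neq0$, each of the kind considered above. By adjunction, every regular $m$-canonical form on a smooth projective model is $\omega_G$ for a homogeneous $G$ of degree $m(d-n-2)$, unique modulo $F$; see \cite[Sections 4 and 5]{bs}. Theorem \ref{TH: test arcs}, applied to each chart, says which $G$ occur. We denote the space of regular $m$-canonical forms by $V_m$. It depends only on the function field and commutes with extension of $k$.
\end{remark}

\section{Tschirnhaus-Weierstrass coordinates}\label{SECTION: coordinates}

In this section $k$ is any field of characteristic zero. A function field $K/k$ is a finitely generated extension in which $k$ is algebraically closed. For an extension $k'/k$ we write $K_{k'}$ for the fraction field of $K\otimes_kk'$.

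Monomials are ordered by degree and then lexicographically. A nonzero polynomial is \emph{normalised} when its largest monomial has coefficient $1$. The \emph{initial exponent} of a nonzero power series is the exponent of its smallest monomial.

\begin{definition}
A \emph{polarised field} $(K,V)$ over $k$ is a function field $K/k$ with a nonzero finite-dimensional $k$-subspace $V\subset K$ whose ratios generate $K$. We identify $V$ with $hV$ for $h\in K^\times$. Equivalently, it is a variety $X\subset\PP(V^\vee)$ contained in no hyperplane. We call it \emph{non-uniruled} when $X_{\bar k}$ is not uniruled.

A construction on polarised fields is \emph{canonical} when it commutes with isomorphisms and with base change along every embedding $k\to k'$.
\end{definition}

The isomorphisms of polarised fields are the projective equivalences of the corresponding varieties.

\begin{lemma}\label{LEMMA: finite}
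A non-uniruled polarised field has finitely many automorphisms.
\end{lemma}

\begin{proof}
Over $\bar k$ they form a closed subgroup of $\mathrm{PGL}(V)$ acting faithfully on $X$. If it were infinite, it would contain the additive or the multiplicative group, whose orbits would cover a dense subset of $X$ by rational curves.
\end{proof}

Given local coordinates, we single out a basis of a space of functions by cancelling coefficients.

\begin{definition}\label{DEF: TW basis}
Let $q$ be a smooth $k$-point on a model of $K$, and let $f=(f_1,\ldots,f_n)$ be such that $f-f(q)$ is a system of local parameters. Let $W\subset\mO_q$ be a finite-dimensional subspace that generates the field $K$, and expand its elements in these parameters.

The \emph{Tschirnhaus-Weierstrass basis}, or \emph{TW-basis}, of $W$ is the unique basis $b_1,\ldots,b_N$ with increasing initial exponents such that the initial monomial of $b_i$ has coefficient $1$ in $b_i$ and $0$ in all other $b_j$. With an indeterminate $\lambda$, put $\theta=\sum_j\lambda^jb_j$. The \emph{TW-equation} is the normalised irreducible polynomial $\Phi\in k[\lambda,T_1,\ldots,T_n,Z]$ with $\Phi(\lambda,f,\theta)=0$.
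\end{definition}

Since $k$ is algebraically closed in $K(\lambda)$, the polynomial $\Phi$ is absolutely irreducible, and it does not change when $k$ is extended.

\begin{lemma}\label{LEMMA: equation}
If $(K,W,f,q)$ and $(K',W',f',q')$ have the same TW-equation, then there is a $k$-isomorphism $K\to K'$ sending $f$ to $f'$ and each $b_j$ to $b'_j$.
\end{lemma}

\begin{proof}
Two different embeddings of $K$ over $k(f)$ differ on some $b_j$, hence on $\theta$. So $K(\lambda)=k(\lambda,f,\theta)$, and we obtain an isomorphism $K(\lambda)\to K'(\lambda)$ with $(\lambda,f,\theta)\mapsto(\lambda,f',\theta')$. It maps $K$, which is the algebraic closure of $k(f)$ in $K(\lambda)$, onto $K'$. Comparing coefficients of $\lambda^j$ gives $b_j\mapsto b'_j$.
\end{proof}

\begin{theorem}\label{TH: coordinates}
There is a canonical construction which assigns to every non-uniruled polarised field $(K,V)$ over $k$ a transcendence basis $f_1,\ldots,f_n$ of $K/k$.
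\end{theorem}

\begin{proof}
We use induction on $n$, over all ground fields at once. For $n=0$ the basis is empty. Let $n\geq1$.

\emph{Step 1: a pencil.} Let $\Fr$ be the bundle of cotangent frames over the smooth locus of $X$, and put
\[k''=k(\Fr\times\Fr)\ \subset\ k'=k(\Fr\times\Fr\times X).\]
The variety $X_{k'}$ carries two tautological framed points $p_1,p_2$ and a tautological point $q$. At a framed point, expand the sections of $\mO_X(1)$ using a local trivialisation and local parameters whose differentials are the frame. The initial exponent does not depend on these choices. So $V\otimes k'$ contains a section $v_i$ with the largest initial exponent at $p_i$, and it is unique up to a scalar.

We may take $v_i$ to be defined over the function field of the $i$-th factor. Then neither section vanishes at $q$, and $v_2$ does not vanish at $p_1$. On the other hand $v_1$ vanishes at $p_1$, because $\dim V\geq2$. Thus $v_1/v_2$ is not constant. Let $h_1$ be its scalar multiple with $h_1(q)=1$.

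\emph{Step 2: the fibre.} Let $k_1$ be the algebraic closure of $k'(h_1)$ in $K_{k'}$. Then $K_{k'}$, with the $k_1$-span of $V$, is a polarised field of dimension $n-1$ over $k_1$. It is non-uniruled, because a variety fibred in uniruled varieties is uniruled. By induction it has a canonical transcendence basis $h_2,\ldots,h_n$. So $h=(h_1,\ldots,h_n)$ is a transcendence basis of $K_{k'}/k'$.

The fibration is already defined over $k''$. By canonicity $h_2,\ldots,h_n$ lie in $K_{k''}$, and so does a scalar multiple of $h_1$. As $q$ is generic over $k''$, the functions $h-h(q)$ are local parameters at $q$.

\emph{Step 3: invariants of the auxiliary points.} Let $\Phi$ be the TW-equation, over $k'$, of the space $(V\otimes k')/v_2$ with respect to $h$ and $q$. Let $k_0\subset k'$ be the field generated over $k$ by its coefficients. Go through the coefficients in the monomial order, and keep each one that is transcendental over $k$ and those already kept. This gives a transcendence basis $j_1,\ldots,j_l$ of $k_0/k$.

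We claim that every $h_i$ is algebraic over $K(j_1,\ldots,j_l)$. Let $\Omega$ be an algebraic closure of $k'$, and let $\tau\in\Aut(\Omega/k_0)$ act on $K_\Omega$, fixing $K$. The space $(V\otimes\Omega)/\tau(v_2)$ has TW-equation $\tau(\Phi)=\Phi$ with respect to $\tau(h)$ and $\tau(q)$. By Lemma \ref{LEMMA: equation}, some $\Omega$-automorphism of $K_\Omega$ sends $h$ to $\tau(h)$ and $(V\otimes\Omega)/v_2$ to $(V\otimes\Omega)/\tau(v_2)$. It is therefore an automorphism of the polarised field. By Lemma \ref{LEMMA: finite}, the orbit of $h_i$ under $\Aut(\Omega/k_0)$ is finite. The fixed field of this group is $k_0$ in $\Omega$, and hence $K_{k_0}$ in $K_\Omega$. So $h_i$ is algebraic over $K_{k_0}$, which proves the claim.

\emph{Step 4: elimination of the points.} The elements $j_1,\ldots,j_l$ remain algebraically independent over $K$. Let $\Theta_i\in K[J_1,\ldots,J_l,Z]$ be the normalised irreducible polynomial with $\Theta_i(j_1,\ldots,j_l,h_i)=0$. Let $K_0\subset K$ be generated over $k$ by the coefficients of $\Theta_1,\ldots,\Theta_n$. All the $h_i$ are algebraic over the compositum $K_0k'$, and they are algebraically independent over $k'$. Therefore $K_0$ has transcendence degree $n$ over $k$. Go through the coefficients of $\Theta_1,\ldots,\Theta_n$ in order and select as in Step 3. The result is a transcendence basis $f_1,\ldots,f_n$ of $K/k$.

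The only choices made were scalar factors of $v_1$ and $v_2$, which affect neither $h$ nor $\Phi$. So the construction commutes with isomorphisms. It also commutes with base change, which preserves initial exponents, algebraic independence, the relative algebraic closure in Step 2, and the irreducibility of $\Phi$ and of the $\Theta_i$. For the last point, note that $K$ is algebraically closed in $K_{k'}$.
\end{proof}

\begin{definition}
We call $f_1,\ldots,f_n$ the \emph{TW-coordinates} of $(K,V)$. If $K$ is of general type, let $m$ be the least integer for which $V_m$ defines a birational map. Dividing by any nonzero rational $m$-canonical form makes $(K,V_m)$ a polarised field, which is non-uniruled. Its TW-coordinates are called the TW-coordinates of $K$.
\end{definition}

A birational map preserves $V_m$. Consequently \emph{every birational map between varieties of general type identifies their TW-coordinates}.

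\begin{remark}
Let $K$ be of general type and put $W=V_m/(df_1\wedge\cdots\wedge df_n)^{\otimes m}\subset K$. At a general point $q$, the functions $f_1,\ldots,f_n,b_1,\ldots,b_N$ define a birational model in affine space. A birational map that matches two such points becomes the identity on these models. This is the analogue of the scaling theorem of \cite{ss}.
\end{remark}

Taking $q$ to be the generic point gives an invariant of the variety itself.

\begin{definition}
Let $K$ be of general type, with $f$ and $W$ as above. Let $k'$ be a second copy of $K$, and let $q$ be the tautological $k'$-point. Let $\theta\in K_{k'}[\lambda]$ be the element attached to $W\otimes k'$, $f$ and $q$ by Definition \ref{DEF: TW basis}. The \emph{TW-invariant} of $K$ is the normalised irreducible polynomial
\[\Psi_K\in k[\lambda,S_1,\ldots,S_n,T_1,\ldots,T_n,Z]\qquad\mbox{with}\qquad\Psi_K(\lambda,f(q),f,\theta)=0.\]
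\end{definition}

\begin{theorem}\label{TH: invariant}
Two varieties of general type over $k$ are birational over $\bar k$ if and only if their TW-invariants are equal.
\end{theorem}

\begin{proof}
The invariant is preserved by isomorphisms of function fields and by extension of $k$. This proves one direction.

Conversely, let $\Psi_K=\Psi_{K'}=\Psi$, and let $\Omega$ be an algebraic closure of $k(S_1,\ldots,S_n)$. Embed the second copy of $K$ in $\Omega$ by $f(q)\mapsto S$. The TW-equation $\Phi$ at $q$ then becomes an irreducible factor of $\Psi$ in $\Omega[\lambda,T,Z]$. The same holds for the equation $\Phi'$ obtained from $K'$. Since $\Psi$ is irreducible over $k(S)$, its normalised factors are conjugate. So the embeddings can be chosen with $\Phi=\Phi'$. By Lemma \ref{LEMMA: equation} the varieties are birational over $\Omega$. Spreading out the map and its inverse, and specialising, shows that they are birational over $\bar k$.
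\end{proof}

\section{Computational aspects}\label{SECTION: computational}

A field is \emph{presented} by an irreducible polynomial that defines it as a simple algebraic extension of $\Q(u_1,\ldots,u_\nu)$. Polynomials are written densely and integers in binary. Throughout, $\nu$ and the number of variables are bounded by a constant, and \emph{polynomial time} refers to deterministic bit complexity. Number fields of arbitrary degree are the case $\nu=0$.

\begin{remark}\label{REM: operations}
The following standard operations on presented fields take polynomial time.
\begin{enumerate}
\item[(i)] Arithmetic, linear algebra, resultants, characteristic polynomials, and derivatives up to an order given in unary.
\item[(ii)] Factorisation of polynomials, over the field or over its algebraic closure \cite{chistov}. In the second case the output is one factor from each conjugacy class, with its field of definition.
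\item[(iii)] Adjoining a bounded number of elements and finding a primitive element.
\item[(iv)] For a bounded number of elements: testing algebraic independence, finding an irreducible relation, and rewriting the field over a new transcendence basis. The first is the Jacobian criterion. The other two are linear algebra, since B\'ezout's theorem bounds the degrees polynomially.
\item[(v)] Computing the algebraic closure of a presented subfield. One applies (iv) and factors the resulting equation absolutely.
\end{enumerate}
\end{remark}

Each of our algorithms consists of a bounded number of stages. A stage applies these operations polynomially many times to the results of earlier stages, so all sizes stay polynomial.

Puiseux expansions can be computed in polynomial time, by a theorem of Chistov \cite{chistov2}. The form that we need follows quickly from the list above.

\begin{lemma}\label{LEMMA: jets}
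Let $L$ be a presented field and let $Q\in L[t][T]$ be monic and squarefree. Up to conjugation over $L$, the $r$-jets of $Q$, and its power series roots modulo $t^r$, can be computed in time polynomial in $r$ and the size of the input.
\end{lemma}

\begin{proof}
We may assume $r\geq1$. The derivation $d/dt$ extends to the algebra $L(t)[T]/(Q)$. Compute the characteristic polynomial of $\sum_{j<r}\lambda^jT^{(j)}/j!$, which is
\[\prod_{Q(\xi)=0}\Bigl(Z-\sum_{j<r}\lambda^j\xi^{(j)}/j!\Bigr).\]
Its lowest coefficient with respect to $t$ is the product of the lowest coefficients of the factors. A root with no fractional exponent below $r-1$ has an $r$-jet $\eta$ and contributes $Z-\eta(\lambda)$. For any other root, $\xi^{(r-1)}$ has a pole and the contribution does not involve $Z$. So absolute factorisation gives the jets.

For the second claim, increase $r$ until $r-1$ is at least the order of the discriminant of $Q$. Then a root with an $r$-jet equals all its conjugates under $t^{1/e}\mapsto\zeta t^{1/e}$, $\zeta^e=1$, so it is a power series.
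\end{proof}

\begin{theorem}\label{TH: plurigenera}
Fix $n$. Given a hypersurface of dimension $n$ over a presented field and an integer $m\geq1$, a basis of $V_m$ can be computed in time polynomial in $m$ and the size of the input.
\end{theorem}

\begin{proof}
If $d<n+2$ then $V_m=0$. Otherwise a linear change of coordinates brings us to the setting of Section \ref{SECTION: forms}. By Remark \ref{REM: projective}, it suffices to compute the conditions \eqref{EQ: test} in each chart.

There are at most $d\,(\delta(\delta B+1))^n$ test arcs of weight at most $\delta B$. Arcs that are conjugate over $k(s_1,\ldots,s_n)$ impose the same conditions on $G$. We obtain a representative of each class by $n+1$ successive applications of Lemma \ref{LEMMA: jets}, adjoining the coefficients of one jet each time. The coordinates $\alpha_1,\ldots,\alpha_n$ are polynomials in $t$, so $b_0=\ord_tD_n(\alpha)$ is known and polynomially bounded. Since $\ord_tF_y(\alpha)\leq b_0$, we need $\alpha_{n+1}$ only modulo $t^{m(b_0+1)}$.

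Now \eqref{EQ: test} is a system of linear equations for the coefficients of $G$, over a finite extension of $k(s_1,\ldots,s_n)$. Expand it in a basis of that extension, clear denominators and compare coefficients in the $s_i$. This gives a linear system over $k$ of polynomial size.
\end{proof}

A polarised field is given by a presentation of $K$ over $k$ and a basis of $V$. The dimension of $V$ is not assumed to be bounded.

\begin{lemma}\label{LEMMA: computing coordinates}
For fixed $n$, the TW-coordinates of a non-uniruled polarised field can be computed in polynomial time.
\end{lemma}

\begin{proof}
We follow the proof of Theorem \ref{TH: coordinates}. The field $k'$ is a compositum of three copies of $K$ with $2n^2$ indeterminates. The degree of $X$ is polynomially bounded by B\'ezout's theorem, and a nonzero element of $V$ vanishes to order at most $\deg X$ at a smooth point. So $v_1$ and $v_2$ are found from the derivatives of a basis up to that order, by row reduction.

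Step 2 consists of operation (v) and one recursive call. In Step 3 we compute the derivatives with respect to $v_1/v_2,h_2,\ldots,h_n$ over $k''$, evaluate them at the generic point $q$, and rescale the first parameter. Row reduction gives the TW-basis, and operation (iv) gives $\Phi$ and the $j_i$. Step 4 is again operation (iv), with $l\leq2n^2+3n$.

The recursion has depth $n$, and each level raises the transcendence degree of the ground field by at most $2n^2+3n+1$. So the number of variables and the number of stages are bounded.
\end{proof}

We can now put the pieces together.

\begin{theorem}\label{TH: main}
Fix $n$. Over presented fields $k$ of bounded transcendence degree, and in particular over number fields, the following can be done in deterministic polynomial time.
\begin{enumerate}
\item Decide whether a hypersurface of dimension $n$ is of general type, and if so compute its TW-coordinates and its TW-invariant.
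\item For two such hypersurfaces of general type, list all birational maps between them over $k$, and all birational maps over $\bar k$ up to conjugation. In particular, decide birational equivalence over $k$ and over $\bar k$.
\item For two non-uniruled polarised fields of dimension $n$, do the same for projective equivalences.
\end{enumerate}
\end{theorem}

\begin{proof}
By the theorem of Hacon and McKernan, Takayama and Tsuji \cite{hm,takayama,tsuji}, there is a constant $m_n$ such that $V_m$ defines a birational map for all $m\geq m_n$ and all $n$-dimensional varieties of general type. We compute $V_1,\ldots,V_{m_n}$ by Theorem \ref{TH: plurigenera}. To test whether the ratios $e_j$ of a basis generate $K$, we look for a transcendence basis $x$ among them and check whether $\sum\lambda^je_j$ generates $K(\lambda)$ over $k(\lambda,x)$. This decides general type and finds the least birational $m$. Lemma \ref{LEMMA: computing coordinates} gives the TW-coordinates. One more row reduction and operation (iv) give $\Psi_K$. This proves (1), and it reduces (2) to (3).

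Let $(K,V)$ and $(K',V')$ have TW-coordinates $f$ and $f'$. By Theorem \ref{TH: coordinates}, every isomorphism over $\bar k$ sends $f$ to $f'$. So there is none unless $[K:k(f)]=[K':k(f')]$. In that case choose a primitive element of $K$ over $k(f)$, with minimal polynomial $M(f,Z)$. The $\bar k$-isomorphisms $K_{\bar k}\to K'_{\bar k}$ with $f\mapsto f'$ correspond to the roots of $M(f',Z)$ in $K'_{\bar k}$.

Factor $M(f',Z)$ over $K'$. For each irreducible factor, let $L/K'$ be the extension that it defines, and compute the algebraic closure $k_L$ of $k$ in $L$. The factor has a root in $K'_{\bar k}$ if and only if $[k_L:k]=[L:K']$. It then gives one conjugacy class of isomorphisms, represented over $k_L$. The linear factors give those defined over $k$. Finally, we keep the maps that send $V$ to a multiple of $V'$. To test this, let $e_1,\ldots,e_N$ be the images of a basis of $V$. We need $\dim V'=N$ and a nonzero $e'\in V'\otimes k_L$ with $e'e_j/e_1\in V'\otimes k_L$ for all $j$, which is a linear problem. In case (2) this test is unnecessary.
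\end{proof}

The value of $m_n$ is needed only to recognise that a variety is \emph{not} of general type. For inputs of general type one simply increases $m$ until the map is birational. We close with the algorithm for this case.

\medskip

\begin{algorithmic}
\REQUIRE{Two hypersurfaces of general type and dimension $n$ over $k$, with function fields $K_1,K_2$.}
\ENSURE{All $k$-isomorphisms $K_1\to K_2$.}
\FOR{$i=1,2$}
  \STATE Compute $V_1,V_2,\ldots$ from test arcs until some $V_m$ is birational;
  \STATE Compute the TW-coordinates $f^{(i)}$ of $(K_i,V_m)$;
\ENDFOR
\IF{$[K_1:k(f^{(1)})]\neq[K_2:k(f^{(2)})]$}
  \STATE Report that there is no isomorphism and stop;
\ENDIF
\STATE Find a primitive element $\beta$ of $K_1/k(f^{(1)})$ and its minimal polynomial $M(f^{(1)},Z)$;
\STATE Find the roots $\beta_1,\ldots,\beta_s$ of $M(f^{(2)},Z)$ in $K_2$;
\STATE Return the maps $(f^{(1)},\beta)\mapsto(f^{(2)},\beta_j)$ for $j=1,\ldots,s$.
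\end{algorithmic}

\end{document}
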